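\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\cF}{\mathcal F}
\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}
\title{Complexity of the Elementary Theory of a Torsion-Free Hyperbolic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a torsion-free hyperbolic group. We show that sentences with $k$ blocks of quantifiers can be decided over $\Gamma$ in time bounded by a tower of $O(k)$ exponentials. Hence the $\forall\exists$-theory of $\Gamma$ is elementary recursive, and the whole theory is decidable in time bounded by a tower of linear height. A tower of growing height is necessary already for free groups.
\end{abstract}

\section{Introduction}

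Kharlampovich and Myasnikov \cite{KM} proved that a torsion-free hyperbolic group has decidable elementary theory. Their proof gives no bound on the running time. Put $\exp_0(n)=n$ and $\exp_{j+1}(n)=2^{\exp_j(n)}$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a torsion-free hyperbolic group with a finite generating set $S$. There are a constant $C$ and an algorithm which, given a prenex sentence of length $n$ with constants from $S$ and $k\ge1$ blocks of like quantifiers, decides in time $\exp_{Ck}(n)$ whether it holds in $\Gamma$.
\end{theorem}

The proof is completed in Section \ref{alg}. The theorem has two consequences.

\begin{theorem}\label{ae}
The $\forall\exists$-theory of $\Gamma$ is elementary recursive. So is every fragment with a bounded number of alternations of quantifiers.
\end{theorem}

\begin{theorem}\label{tower}
The elementary theory of $\Gamma$ is decidable in time $\exp_{O(n)}(1)$. If $\Gamma$ is non-abelian free, then for some $\varepsilon>0$ it is not decidable in time $\exp_{\lfloor n^\varepsilon\rfloor}(1)$.
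\end{theorem}

Equations over $\Gamma$ were solved by Rips and Sela \cite{RS}, and the existential theory is decidable in polynomial space, see \cite{CE}. Decidability of the theory of a free group was obtained in \cite{KMfree}. Quantifier elimination to boolean combinations of $\forall\exists$-formulas over $\Gamma$ is due to Sela \cite{Sela} and was made effective in \cite{KM}. We know of no published bound on the complexity of the whole theory, even for a free group.

From this body of work we use only that $\Gamma$ is an elementary subgroup of $\Gamma*\mathbb Z$. The main step is Theorem \ref{cert}. It implies that, for a suitable normal form, all but boundedly many letters of a tuple can be replaced by free generators without changing the truth of a given formula. Therefore shortest solutions of formulas are very repetitive, and finite automata can handle them. We do not bound the cost of the quantifier elimination in \cite{KM}, and we do not treat groups with torsion.

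Several ideas are borrowed. Replacing subwords by free letters goes back to Merzlyakov \cite{Mer}, and compressing shortest solutions of equations to Plandowski and Rytter \cite{PR} and Je\.z \cite{Jez}. Lemma \ref{markers} is modelled on the standard paths of \cite{BBFS}, Section \ref{traces} on the cylinders and slices of \cite{RS}, and Section \ref{codes} on the locally consistent parsing of \cite{MSU}.

\section{Preliminary facts}

A quantity is \emph{elementary} in $n$ if it is at most $\exp_C(n)$, where $C$ depends only on $\Gamma$.

\subsection{The group $\Gamma*F$}

For cyclic $\Gamma$, Theorem \ref{main} follows from the bound for Presburger arithmetic \cite{Op}. So let $\Gamma$ be non-abelian. Put $G_m=\Gamma*F(t_1,\dots,t_m)$ and $G=\bigcup G_m$. Every non-abelian torsion-free hyperbolic group $H$ is an elementary subgroup of $H*\mathbb Z$ (\cite{Sela}; see \cite[Theorem 2.1]{GLS}). Hence $\Gamma$ is an elementary subgroup of $G$, and we work in $G$.

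For a countable free group $F$ and any $m$, there is an isomorphism $G\to G*F$ fixing $G_m$. Thus \emph{adding a countable free factor to a group isomorphic to $G$ does not change the truth of formulas}. We use this without comment.

The Cayley graph of $G$ with respect to $S\cup\{t_i\}$ is $\delta$-hyperbolic, $\delta\ge1$. We write $(x|y)_h$ for the Gromov product and $O(\delta)$ for a quantity bounded by an absolute multiple of $\delta$. Besides approximation by trees, we use the following facts, the first two of which are standard \cite{CDP}.
\begin{enumerate}
\item[(H1)] $(x_0|x_l)_h\ge\min_i(x_i|x_{i+1})_h-\delta\lceil\log_2l\rceil$.
\item[(H2)] There is $C_\Gamma$ such that every $g\ne1$ has a geodesic axis $\ell$, along which its powers translate up to an error $O(\delta)$. Its translation length is at least $1/C_\Gamma$, and $d(y,\ell)\le C_\Gamma d(y,gy)$ for all vertices $y$.
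\item[(H3)] Given $s$, no element interchanges, up to an error $s$, the ends of a sufficiently long geodesic.
\end{enumerate}
For (H3), note that $g^2\neq1$ would move the ends by at most $2s$. By (H2) the ends would be near the axis of $g$, and $g$ would move them a bounded distance.

\subsection{Tripod forms and levels}

Alphabets are countable and carry an involution $a\mapsto a^{-1}$ without fixed points. Put $c=5$.

\begin{definition}
Let $G'\cong G$ and let $\pi:F(A)\to G'$ be a homomorphism. A \emph{tripod form} on $G'$ is a set of reduced words, called \emph{legal}, which contains $A$, is closed under subwords and inverses, is mapped bijectively onto $G'$, and has the following property. Any legal $u,v$ can be written without cancellation as
\begin{equation}\label{T}
u=u_1\xi_1\beta,\qquad v=\beta^{-1}\xi_2v_1
\end{equation}
so that the legal word for $\pi(uv)$ is $u_1\xi_3v_1$, where $|\xi_1|,|\xi_2|,|\xi_3|\le c$.
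\end{definition}

The \emph{norm} $\|w\|$ of $w\in F(A)$ is the least number of legal words with product $w$. It is also the least number of legal pieces into which the reduced word $w$ can be cut.

\begin{lemma}\label{local}
A word is legal if its subwords of length at most $c+1$ are legal.
\end{lemma}
\begin{proof}
By induction it suffices to show that $uwv$ is legal when $uw$ and $wv$ are legal and $|w|=c$. Apply (\ref{T}) to $u$ and $wv$. Here $\beta$ is empty, so the legal word for $\pi(uwv)$ ends in $v$. The rest of it is legal and has value $\pi(uw)$, so it is $uw$.
\end{proof}

\begin{definition}
A \emph{level} is a pair $(K,Z)$, where $K\le F(A)$ and $Z=Z^{-1}\subseteq A\cap K$. The letters in $Z$ are called \emph{real}. The \emph{group of the level} is
\[G'(K,Z)=(G'*K)/\langle\!\langle a^{-1}\pi(a):a\in Z\rangle\!\rangle .\]
Levels are ordered by inclusion in both coordinates.
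\end{definition}

We have $K=F(Z)*K'$ and $G'(K,Z)=G'*K'\cong G$. The \emph{rank} of the level is the rank of $K'$. Its \emph{size} is the maximum of its rank and $|Z|$. The group of a level maps to the group of every higher level, and the top level $(F(A),A)$ has group $G'$. We often denote a level and its subgroup by the same letter.

Let $X_K$ be the based folded graph of $K$ \cite{St}. Real letters label \emph{real loops} at the base. The base and the vertices of valence at least three are \emph{branch vertices}. They cut the graph into real loops and \emph{arcs}. A level of rank $r$ has at most $3r$ arcs.

A level is \emph{good} if $X_K$ is finite and each edge lies on a legal loop at the base. Then all arcs have legal labels. A subgroup generated by finitely many legal words is good. Goodness is preserved by finite joins, and by identifying vertices and folding.

For a good level $\Lambda$, define $\Lambda^\sharp$ as follows. Adjoin the labels of all arcs. Also adjoin, as real letters, the labels of all edges on paths of length at most $2c$ starting at branch vertices. These edges map to real loops of $X_{\Lambda^\sharp}$.

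\medskip\noindent\textbf{Derived forms.}
Let $L$ be any level. Let $T$ be the set of oriented edges of $X_L$ other than real loops, and let $U$ be a new infinite alphabet. Put
\[A_L=A\sqcup T\sqcup U,\qquad G_L=G'*F(T\sqcup U).\]
Call a reduced word over $A_L$ legal if its maximal subwords over $A$ are legal. By the normal form theorem for free products, this is a tripod form on $G_L$, and the words $\xi_i$ can be taken over $A$.

Reading loops in $X_L$ gives an embedding $\iota:L\to F(A_L)$ that preserves legality. It presents $G_L$ as the free product of $G'(L)$ and a free group. If $\Lambda\le L$, then $X_\Lambda$ inherits $A_L$-labels from $X_L$, and these determine its $A$-labels.

For $K\le F(A_L)$ and $Z\subseteq A\cap K$, define $G'(K,Z)$ by the same formula as before. If $Z'\subseteq(T\cup U)\cap K$, then
\[G_L(K,Z\cup Z')=G'(K,Z)*F\big((T\cup U)\setminus Z'\big).\]
So the truth of a formula does not depend on which letters outside $A$ are real. Unless stated otherwise, such letters are not real and are counted in the rank.

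\begin{lemma}\label{normalize}
Let $(K,Z)$ be a good level of rank at most $r$, with $|Z|\le z$, and let $r,z,m\ge2$. Apply $\sharp$ a total of $O(\log m)$ times, adjoining suitable real letters each time. This gives a good level of rank at most $rm^{O(1)}$, with at most $(rz)^{m^{O(1)}}$ real letters, in whose group every element of $K$ of norm at most $m$ equals a legal word belonging to that level. The same holds for a derived form.
\end{lemma}
\begin{proof}
Move the junctions between legal pieces to the ends of the arcs containing them. This writes an element of norm at most $m$ as a product of at most $2m$ legal elements of $K^\sharp$.

Now let $u,v$ be legal elements of a good level $\Lambda$, written as in (\ref{T}). Free cancellation in $uv$ stops at a branch vertex. It goes at most $c$ letters beyond $\beta$, since otherwise $u_1\xi_3v_1$ would have a non-empty subword of value $1$. Hence $u_1,v_1\in\Lambda^\sharp$, and $\xi_1,\xi_2$ are words in real letters of $\Lambda^\sharp$. Adjoin, as real letters, the letters of all words $\xi_3$ arising in this way. Since $\xi_1\xi_2$ determines $\xi_3$, the number of real letters grows polynomially. Now $uv=u_1\xi_3v_1$ in the group of the new level.

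Each such step halves the number of legal factors. It multiplies the rank by at most $3+12c$, even when letters outside $A$ are counted in the rank.
\end{proof}

\section{Effective description of extensions of a level}

We show that a good level of bounded size above $\Lambda$ is, up to a free factor and its real letters, contained in one of boundedly many levels determined by $\Lambda$.

\begin{lemma}\label{repeat}
Let $X$ be a finite connected folded graph, $\Delta$ a subgraph with $v$ edges, and $\lambda\ge1$. There is a folded quotient of $X$, of rank at most $\operatorname{rank}X+v/\lambda$, in which the image of $\Delta$ contains no two distinct reduced paths of length $\lambda$ with the same label.
\end{lemma}
\begin{proof}
While such paths exist, identify their initial vertices and fold. This process terminates, and each step raises the rank by at most one. It suffices to show that a step $X\to X'$ which raises the rank removes at least $\lambda$ edges from the image of $\Delta$.

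Glue a band $[0,\lambda]\times[0,1]$ to $X$ along the two paths. The resulting complex maps to $X'$ by collapsing vertical segments. The induced map on fundamental groups is a surjection between free groups of equal rank, so it is injective.

Consider the $\lambda$ vertical segments through midpoints of edges. A cycle formed by them would lift to a closed path in the universal cover, which is a tree of trees and strips. This path would cross some strip and immediately cross it back. The sides of a strip are embedded, so it would return along the same segment, a contradiction. Thus the $\lambda$ identifications of edges form a forest, as required.
\end{proof}

\begin{lemma}\label{resolve}
Let $\Lambda$ be good, let $b\ge1$ and $z\ge0$, and let $\Delta\subseteq X_\Lambda$ contain the base and have at most $b$ components. There is a good level $\Lambda[\Delta,b,z]\ge\Lambda$, with rank increased by at most $4b$ and with at most $4z$ new real letters, which has the following property.

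Suppose a labelled graph with at most $b$ components maps, preserving labels, onto $\Delta$ and onto a rose. Suppose the rose has at most $b$ petals of length at most $\lambda$ and at most $z$ further petals of length one. Then reduced paths of length $\lambda$ in $\Delta$ with equal labels have equal images in $X_{\Lambda[\Delta,b,z]}$.
\end{lemma}

We allow $\lambda=0$. Then there are no petals of the first kind, and the conclusion is that all vertices of $\Delta$ map to the base.

\begin{proof}
Consider the good levels above $\Lambda$ with rank increased by at most $2b$ and with at most $2z$ new real letters. Choose one, $\Lambda_1$, minimizing the number $v$ of edges in the image of $\Delta$.

Given a graph and a rose as in the statement, glue the rose to the base of $X_\Lambda$, identify the two images of the graph, and fold. Declare the labels of the further petals real. The result is a quotient of $X_\Lambda$. It requires one new generator for each petal of the first kind and one for each component of the graph. So it is one of the levels considered, and $v\le b\lambda+z$.

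If $v>2z$, it follows that $\lambda\ge v/2b$ for every such rose. Apply Lemma \ref{repeat} to the image of $\Delta$ in $X_{\Lambda_1}$, with length $\lceil v/2b\rceil$.

If $v\le2z$, then $\Delta$ has at most $2z$ labels up to inversion. In $X_\Lambda$, identify a vertex of each component of $\Delta$ with the base, and adjoin these labels as real letters. All vertices of $\Delta$ then map to the base.
\end{proof}

We use three \emph{moves} on good levels over $A$.
\begin{enumerate}
\item[(I)] Pass to $\Lambda[\Delta,b,z]$, where $\Delta$ is a union of the base, arcs and real loops. One such level is fixed for each $\Lambda,\Delta,b,z$.
\item[(II)] Pass to $\Lambda^\sharp$.
\item[(III)] Adjoin the label of an edge at the base as a real letter.
\end{enumerate}

\begin{prop}\label{split}
Let $\Lambda$ be good. Let $L$ lie above all levels obtained from $\Lambda$ by at most $b=3r+1$ moves \textup{(I)} with parameters $b,z$. Let $(K,Z)$ be a good level over $A_L$ of rank at most $r$, with $\iota\Lambda\le K$, $Z\subseteq A\cup U$ and $|Z|\le z$. Then, for one of those levels $\Lambda'$,
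\[K=K_0*F(k_1,\dots,k_d),\qquad\gp{\iota\Lambda,Z}\le K_0\le\gp{\iota\Lambda',Z}.\]
Moreover, every legal $x\in K$ is a product of elements of $K_0$ and elements $k_j^{\pm1}$ in which every consecutive subproduct has norm $O(b^2)$.
\end{prop}
\begin{proof}
Put $Y=X_K$. All graphs carry $A_L$-labels.

\emph{Removing arcs.} We construct levels $\Lambda_i$, subgraphs $C_i$ of the fibre product $Y\times X_{\Lambda_i}$, and distinct arcs $e_i$ of $Y$. The graph $C_i$ contains the base, has no other vertex of valence less than two, and has at most $i+1$ components. Its image in $Y$ avoids $e_0,\dots,e_{i-1}$. Start with $\Lambda_0=\Lambda$ and $C_0\cong X_\Lambda$.

Both projections of $C_i$ are immersions, so their images are unions of the base, arcs and real loops. Let $\Delta_i$ be the image in $X_{\Lambda_i}$, and put $\Lambda_{i+1}=\Lambda_i[\Delta_i,b,z]$. The image in $Y$, with its branch vertices identified and with $A$-labels, is a rose as in Lemma \ref{resolve}.

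If this image contains no arc, stop and put $t=i$, $\Lambda'=\Lambda_{t+1}$. All vertices of $\Delta_t$ map to the base of $X_{\Lambda'}$.

Otherwise let $e_i$ be its longest arc, and let $C_i'$ be the image of $C_i$ in $Y\times X_{\Lambda_{i+1}}$. By Lemma \ref{resolve}, $e_i$ has exactly one lift $\tilde e_i$ in $C_i'$. Delete the interior of this lift. Then repeatedly prune vertices of valence less than two, other than the base. This gives $C_{i+1}$. The pruned part is a forest $F_i$. Clearly $t\le3r$.

\emph{Reduced paths in $F_i$ have norm $O(b)$.} Mark the base of $C_0$. In $C_{i+1}$, mark the images of earlier marks and the at most two vertices whose valence has dropped. We claim that a reduced path whose interior vertices are unmarked and of valence two is legal. This holds in $C_0$ because $\Lambda$ is good. Such a path in $C_i'$ lifts to such a path in $C_i$, since $C_i\to C_i'$ is a surjective immersion and only the base can be a leaf. The claim follows by induction. A reduced path in $F_i$ meets $O(b)$ marks and a bounded number of vertices of valence at least three in $C_i'$, so it has norm $O(b)$.

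\emph{Rebuilding $Y$.} Let $Y_i$ be $Y$ without the interiors of $e_0,\dots,e_{i-1}$. By descending induction we construct graphs $Q_i\subseteq\hat Q_i$, maps $C_i\to Q_i$, and homotopy equivalences $\hat Q_i\to Y_i$. Let $\hat Q_t=Y_t$, and let $Q_t$ be the rose of real loops.

To obtain $Q_i$ and $\hat Q_i$, glue $C_i'$ to $Q_{i+1}$ and to $\hat Q_{i+1}$ along $C_{i+1}$. A component of $F_i$ not attached to $C_{i+1}$ contains an end of $\tilde e_i$. In $\hat Q_i$ only, join one such end to its image in $Y_t$ by an edge with empty label. Thus $\hat Q_i$ arises by first attaching trees, each at one point, and then one arc lying over $e_i$. So $\hat Q_i\to Y_i$ is a homotopy equivalence.

The graph $Q_0$ is the union of the rose and the image of $C_0$, so it is connected. Hence $K_0=\pi_1Q_0$ is a free factor of $K=\pi_1\hat Q_0$ containing $\iota\Lambda$ and $Z$. The second projections map $Q_0$ to the folded graph of $\gp{\iota\Lambda',Z}$, because all vertices of $\Delta_t$ go to the base. Therefore $K_0\le\gp{\iota\Lambda',Z}$.

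\emph{Norms.} We claim that every prefix of a reduced path $p$ in $\hat Q_i$ has label $uw$, where $u$ is a prefix of the reduced label of $p$ and $\|w\|=O(b(t-i))$. This is clear for $i=t$.

After the trees are attached, a reduced path is an old reduced path with a path of norm $O(b)$ added at each end. This increases the bound by $O(b)$. Attaching $\tilde e_i$ does not increase it, since no occurrence of $e_i$ cancels in the image of a reduced path. Indeed, such a cancellation would give a non-trivial reduced loop with null-homotopic image. The claim follows.

Extend a spanning tree of $Q_0$ to one of $\hat Q_0$, and let the $k_j$ correspond to the remaining edges outside $Q_0$. Paths in this tree have norm $O(b^2)$. If $x$ is legal, then all prefixes of its reduced loop in $\hat Q_0$ have norm $O(b^2)$. Reading this loop with respect to the tree gives the required product.
\end{proof}

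\begin{lemma}\label{hopf}
Let $K$ be a finitely generated free group generated by a subgroup $H$ and $d$ further elements. Suppose $K=K_0*F_{d'}$ with $H\le K_0$. Then $d'\le d$. If $d'=d$, then the natural map $H*F_d\to K$ is an isomorphism.
\end{lemma}
\begin{proof}
Killing $K_0$ gives $d'\le d$. If $d'=d$, the map $K_0*F_d\to K$ is a surjection between free groups of equal finite rank, so it is injective.
\end{proof}

\section{A global bound for certificates}

\begin{theorem}\label{cert}
Let $G'\cong G$ have a tripod form. Let $\theta$ be a prenex formula without constants, of length $n$ and with $k\ge0$ blocks of quantifiers, and let $\bar w$ be a tuple of legal words. There is a good level of size at most $\exp_{O(k+1)}(n)$, containing $\bar w$, such that for every level $L$ above it
\[G'(L)\models\theta(\bar w)\iff G'\models\theta(\bar w).\]
The bound depends neither on the form nor on $\bar w$.
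\end{theorem}

We call such a level a \emph{certificate}.

\begin{proof}
An equation that fails in $G'$ fails at every level. For an equation that holds, apply Lemma \ref{normalize} to $\Lambda_0=(\gp{\bar w},\emptyset)$. Boolean combinations are handled by joins.

It remains to treat $\theta(\bar w)=\exists\bar x\,\phi(\bar w,\bar x)$, assuming that $\phi$ has certificates of size at most $N\ge n$ in all tripod forms. We need a certificate for $\theta$ of size elementary in $N$. If $\theta(\bar w)$ holds in $G'$, take a certificate for $\phi$ at a witness.

Suppose that $\theta(\bar w)$ fails in $G'$. Below we specify a number $B$, elementary in $N$. Let $\Lambda_\infty$ be the join of all levels reachable from $\Lambda_0$ by at most $B$ moves, with all parameters and all sizes along the way at most $B$. Its size is elementary in $N$. Suppose that $\theta(\bar w)$ holds at a level $L\ge\Lambda_\infty$. We will show that it holds in $G'$, a contradiction.

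Choose legal words $\bar x$ over $A_L$ with $G_L\models\phi(\iota\bar w,\bar x)$. Take a certificate for this in the derived form. Let $Y$ be its subgroup and $Z_Y$ its set of real letters in $A$. Then $Y$ is generated by $Z_Y$ and at most $2N$ further elements, and
\begin{equation}\label{true}
G'(K,Z)\models\phi(\iota\bar w,\bar x)\quad\text{if }Y\le K\le F(A_L),\ Z_Y\subseteq Z\subseteq A\cap K.
\end{equation}

\emph{Positions.} A \emph{position} is a pair $P=(\Lambda,Z)$ with these properties:
\begin{itemize}
\item $\Lambda$ is obtained from $\Lambda_0$ by moves;
\item $Z\subseteq A$ is finite, symmetric, and contains $Z_Y$ and the real letters of $\Lambda$;
\item every edge at the base of $X_\Lambda$ with label in $Z$ is a real loop.
\end{itemize}
The last property can always be restored by at most $|Z|$ moves (III). We do this tacitly whenever we enlarge $\Lambda$ or $Z$. The choice of $B$ will ensure that $L$ lies above all the levels over $A$ produced by the moves we use.

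Put $H_P=\gp{\Lambda,Z}$. Its graph is $X_\Lambda$ with some loops added at the base. So $\iota$ extends to an embedding of $H_P$ in $F(A_L)$ fixing $Z$. These embeddings are compatible as $P$ increases, and we identify $H_P$ with its image. Put $K_P=\gp{H_P,Y}$.

\emph{A path in $X_{H_P}$ with legal $A_L$-label has legal $A$-label.} Indeed, a subpath of length at most $c+1$ either lies in an arc or meets a branch vertex. In the first case its $A$-label is legal. In the second case its two labels coincide, because $\Lambda^\sharp\le L$. Now apply Lemma \ref{local}.

The construction proceeds in rounds. A round starts at a position $P_1$ and produces increasing positions $P_i=(\Lambda_i,Z_i)$.

\medskip\noindent\textbf{Step 1.} Apply Proposition \ref{split} to $K_{P_1}$. We get $P_2$ and
\[K_{P_1}=K_0*F(k_1,\dots,k_d),\qquad H_{P_1}\le K_0\le H_{P_2}.\]
Write the entries of $\bar x$ as in that proposition, and let $m$ bound the norms of consecutive subproducts. Let $\bar y$ be obtained by replacing each $k_j$ by a new letter $u_j$.

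For $P\ge P_2$, the group $K_P$ is generated by $H_P$ and the $k_j$. Call $P$ \emph{free} if $K_P=H_P*F(k_1,\dots,k_d)$. On reaching a position that is not free, we begin a new round there. By Lemma \ref{hopf}, $d\le2N$ in the first round, and $d$ decreases with each new round. So some round meets only free positions. We describe how such a round ends.

\medskip\noindent\textbf{Step 2.} We perform all cancellations in $\bar y$. Apply Lemma \ref{normalize} to $K_{P_1}$ and $m$, and join the result with $(H_{P_2},Z_2)$. Call this level $(K^*,Z^*)$. Proposition \ref{split}, applied over $\Lambda_2$, gives a position $P_3$ with $Z^*\subseteq Z_3$ and a free factor $K_0^*$ of $K^*$ with
\[\gp{H_{P_2},Z^*}\le K_0^*\le H_{P_3}.\]

Bring the entries of $\bar y$ to reduced form in $G'(K_0^*,Z^*)*F(\bar u)$. Let $s\ne1$ be a syllable from the first factor. It equals a consecutive subproduct of an entry of $\bar y$. Substitute $k_j$ for $u_j$. Then $s$ equals, in $G'(K^*,Z^*)$, an element of $K_{P_1}$ of norm at most $m$, and hence a legal word over $A_L$. This word is not empty, since $G'(K_0^*,Z^*)$ embeds in $G'(K^*,Z^*)$. So $s\ne1$ in $G_L$. Consequently $s\neq1$ in $G'(H_P,Z)$ for all $P=(\Lambda,Z)\ge P_3$.

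\medskip\noindent\textbf{Step 3.} We show that each syllable $s$ is represented in $G'(H_{P_3},Z_3)$ by an element of norm at most $3m$ over $A$.

Obtain $P_4$ from $P_3$ by move (II). Write $H=H_{P_3}$ and $K=K_{P_3}$. Since $P_4$ is free, $K\cap H_{P_4}=H$. The label of a path from the base to a branch vertex of $X_H$ lies in $H_{P_4}$. Hence the base is the only branch vertex of $X_H$ that maps to the base of $X_K$.

In $G'(K,Z_3)$, the element $s$ is represented by some $h\in H$ and also by some $w\in K$ with $\|w\|\le m$. Regard both as loops in $X_K$. Repeatedly delete subpaths $eze^{-1}$, where $e$ is an edge other than a real loop and $z$ is a product of real loops with $\pi(z)=1$. Reduce freely after each deletion.

Such a subpath is not legal, so deleting it does not increase $\|w\|$. The deletions also keep $h$ in $H$. Indeed, the path of $X_H$ over a non-empty $z$ either consists of real loops or lies inside an arc. In the second case it is legal, so $\pi(z)\neq1$.

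In the end $h$ and $w$ are reduced forms of one element in the free product of $G'$ and the free group on the non-real edges of $X_K$. So they cross the same non-real edges, and the real subwords between these have equal values. Replace the real subwords of $h$ read at the base of $X_H$ by those of $w$. Every other real subword of $h$ is legal. It therefore agrees with that of $w$, unless the latter contains a junction of two legal pieces of $w$. Thus $h$ now consists of at most $3m$ paths in $X_H$ with legal $A_L$-labels. Their $A$-labels are legal too.

\medskip\noindent\textbf{Step 4.} Apply Lemma \ref{normalize} to $H_{P_3}$ over $A$. This amounts to moves (II) and enlargements of $Z$. We reach a position $P_5$ at which every syllable equals a legal word. These words are non-empty by Step 2. So in $G'(H_{P_5},Z_5)*F(\bar u)$, the tuple $\bar y$ equals a tuple $\bar y^\circ$ of legal words for the form derived from the \emph{top} level. This is a form on $G'*F(U)$, and we take the $u_j$ in $U$.

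\medskip\noindent\textbf{Step 5.} Take a certificate $Y'\le F(A\sqcup U)$ for $\phi(\bar w,\bar y^\circ)$, and add its real letters from $A$ to the position. Apply Proposition \ref{split} repeatedly to $\gp{H_P,\bar u,Y'}$, using the top level in place of $L$ and regarding the $u_j$ as real. By Lemma \ref{hopf}, as in Step 1, after at most $2N+1$ applications we reach $P_6$ such that $H_{P_6}*F(\bar u)$ is a free factor of $\gp{H_{P_6},\bar u,Y'}$. Hence
\[G'*F(U)\models\phi(\bar w,\bar y^\circ)\iff G'(H_{P_6},Z_6)*F(\bar u)\models\phi(\bar w,\bar y).\]
Since $P_6$ is free, $u_j\mapsto k_j$ identifies the group on the right with $G'(K_{P_6},Z_6)$ and takes $\bar y$ to $\bar x$. By (\ref{true}), both sides hold. Thus $G'\models\theta(\bar w)$.

\medskip\noindent\textbf{The bound $B$.} All rounds together use $O(N^2)$ applications of Lemma \ref{normalize} and Proposition \ref{split}. Let $r\ge N$ and $z\ge r$ bound the current ranks and numbers of real letters. The norms involved are polynomial in $r$, and the rank added by a move (I) does not depend on $z$. So one application replaces $r$ by $r^{O(1)}$ and $z$ by $z^{r^{O(1)}}$.

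Thus all sizes, all parameters and the number of moves have a bound elementary in $N$ and independent of $L$. The same is true of the alternative moves in the hypothesis of Proposition \ref{split}, and of one extra move (II) at any position. Let $B$ be a common bound.
\end{proof}

\section{Shortest solutions of formulas}

Fix sufficiently large constants $\delta\ll\epsilon\ll\sigma\ll D\ll\kappa_0$, in this order. They depend only on $\Gamma$.

\subsection{Markers}

A \emph{marker} is a geodesic segment in $G$ with a chosen vertex, its \emph{centre}, at distance at least $D$ from both ends. An \emph{occurrence} is a pair consisting of a marker and an element of $G$, viewed as the translated segment. It \emph{lies along} $[x,y]$ if $(x|y)_e\le\sigma$ for both of its ends $e$. A finite set of markers is \emph{separated} if, whenever two distinct occurrences lie along a geodesic, the centre of each is at distance at least $D$ from the other.

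\begin{lemma}\label{markers}
A separated set of markers defines a tripod form on $G$ whose letters are elements of $G$. The legal word for $g$ is obtained by cutting $g$ at the centres of certain occurrences lying along $[1,g]$. These include all occurrences contained in a geodesic $[1,g]$.
\end{lemma}
\begin{proof}
The occurrences along $[x,y]$ are ordered by their centres. For such an occurrence $v$, write $v_-,v_0,v_+$ for its first end, centre and last end. Put
\[e(v_\pm,p)=\min\{(v_0|q)_{v_\pm}:d(q,p)\le\rho\},\]
where $\rho=O(\delta)$ is chosen as follows. Let $p$ be $y$ or a later centre, and let $w_0$ be a centre between $v_0$ and $p$. Every geodesic $[v_+,q]$ with $q$ near $p$ passes within $O(\delta)$ of $w_0$, and $\rho$ is this constant.

The product $(v_0|q)_{v_+}$ does not increase when $q$ moves along a geodesic towards $v_+$. Therefore
\begin{equation}\label{mono}
e(v_+,w_0)\le e(v_+,p),\qquad e(v_+,p)=(x|y)_{v_+}+O(\delta).
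\end{equation}
The same holds for $v_-$.

Call a set of occurrences along $[x,y]$ \emph{admissible} if each member $v$ satisfies $e(v_\pm,p_\pm)\le\epsilon$. Here $p_-$ and $p_+$ are the preceding and following centres in the set, or $x$ and $y$ if there are none. By (\ref{mono}), a union of admissible sets is admissible. Let $M(x,y)$ be the largest one. We cut at the centres of those members of $M(x,y)$ for which both numbers are at most $\epsilon/2$. These include the occurrences contained in $[x,y]$.

Call $w$ \emph{firm} for $(x,y)$ if $(x|y)_{w_\pm}\le3\epsilon/4$. A firm occurrence satisfies the admissibility conditions whatever its neighbours are. Restricting and concatenating admissible sets therefore gives
\begin{equation}\label{splice}
M(x,y)=M(x,w_0)\cup\{w\}\cup M(w_0,y).
\end{equation}
The members other than $w$ have the same neighbours on both sides of (\ref{splice}), so they give the same cuts. An occurrence at which we cut has $(x|y)_{w_\pm}\le\epsilon/2+O(\delta)$ and is firm. Hence legal words are closed under subwords. The construction is equivariant and symmetric, and the cut points are distinct.

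Consider a triangle $x,y,z$ with centre $o$. At most two occurrences along any side come within $2\sigma$ of $o$. Every other occurrence between $x$ and $o$ at which $[x,y]$ or $[x,z]$ is cut is firm for both sides. Apply (\ref{splice}) to the last of these. The two sides have the same cuts before it. Thus each side has at most four cuts not shared with another side, and they are consecutive. This is (\ref{T}) with $c=5$.
\end{proof}

\subsection{New segments}

Let $\psi(\bar p,x)$ be a formula without constants, and let $N$ bound the size of its certificates. Fix $\bar p$ in $G$ and geodesics $[1,p_i]$. Let $x$ be a shortest element with $G\models\psi(\bar p,x)$, and let $\gamma$ be a geodesic from $1$ to $x$.

For $\kappa\ge\kappa_0$, a \emph{$\kappa$-weight} assigns integers in $[0,\kappa]$ to the vertices of $\gamma$, subject to one condition. If a translate of one subsegment has its ends within $\sigma$ of the ends of another, in either order, then their total weights differ by at most $\kappa$.

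A subsegment $\zeta$ is \emph{old} if it has a translate whose ends lie either
\begin{itemize}
\item within $\sigma$ of some $[1,p_i]$, or
\item within $\sigma$ of the corresponding ends of a segment obtained by sliding $\zeta$ back along $\gamma$ by at least $\kappa$.
\end{itemize}
Otherwise it is \emph{new}.

\begin{prop}\label{new}
For any $\kappa$-weight, the union of the new segments of weight at most $100\kappa$ has weight elementary in $\kappa+N$.
\end{prop}
\begin{proof}
Otherwise we can choose many such segments $\zeta_1,\zeta_2,\dots$, in this order, far apart in weight from each other and from the ends of $\gamma$. Extend $\zeta_i$ by weight $\kappa^3$ on both sides to get $\zeta_i^+$. Extend $\zeta_i^+$ by weight $\kappa^3$ forwards and $2\kappa^4$ backwards to get a marker $w_i$. Its centre halves the weight of the backward extension. These weights are achieved up to $\kappa$, and the markers are disjoint. Note that a segment of weight $W$ has length at least $W/\kappa-1$. We extract a separated subset.

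Fix $j$. Suppose that translates of $\zeta_i^+$ and $\zeta_{i'}^+$, with $i<i'$, have their ends within $\sigma/2$ of $w_j$. If they have the same direction, and their ends have the same weight coordinates on $w_j$, then a translate of $\zeta_{i'}$ runs along $\zeta_i^+$. This would make $\zeta_{i'}$ old. So there are $O(\kappa^8)$ such indices $i$. Keeping a fraction $1/O(\kappa^8)$ of the markers, we may assume that
\begin{equation}\label{indep}
\text{for $i\ne j$, no translate of $\zeta_i^+$ has its ends within $\sigma/2$ of $w_j$.}
\end{equation}

Suppose occurrences of $w_i$ and $w_j$ violate separation. Up to length $O(D)$, their overlap contains a half of one of them. So it has weight at least $\kappa^4/2$ in both.

Let $i=j$. Opposite directions are excluded by (H3). If the directions agree, the overlap contains the segment $\zeta_i^+$ of the occurrence that ends first. So some $g\ne1$ slides $\zeta_i^+$ back along $w_i$ by an amount $u\ge-O(\sigma)$. If $u\ge\kappa$, then $\zeta_i$ is old. If $u<\kappa$, then by (H2) the segment $\zeta_i^+$ runs along the axis of $g$, apart from length $O(C_\Gamma\kappa)$ at its ends. A power of $g$ then slides $\zeta_i$ back by an amount between $2\kappa$ and $O(\kappa)$, and again $\zeta_i$ is old.

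So $i\ne j$. By (\ref{indep}), neither end of the overlap is a terminal end of a marker. Thus the occurrences have opposite directions and overlap in initial segments. Colour a pair $i<j$ by the weight in $w_i$ of such an overlap, if one exists, and by $\infty$ otherwise.

There is no triangle of a single finite colour $\lambda$. Indeed, each of its three overlaps sends the weight coordinate $t$ to $\lambda-t+O(\kappa\sigma)$. Their composite would reverse a long subsegment of a marker, contrary to (H3). By Ramsey's theorem, an elementary number of markers therefore contains $N+1$ separated ones.

Use the form that Lemma \ref{markers} gives for these. No occurrence lies along any $[1,p_l]$, so each $p_l$ is spelled by at most one letter. Let $a_i$ be the letter of the legal word for $x$ that starts at the centre of $w_i$. Its geodesic runs along the second half of $w_i$. So the $a_i$ are distinct by (\ref{indep}), and $a_i\ne p_l^{\pm1}$ because $\zeta_i$ is new.

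Some $a=a_i$ is not real in a certificate for $\psi(\bar p,x)$. The level $(F(A),A\setminus\{a^{\pm1}\})$ lies above this certificate. So we may replace $a$ everywhere in the word for $x$ by an unused generator $t_l$, and $\psi$ remains true. Each replacement saves length at least $D-O(\delta)$. This contradicts the choice of $x$.
\end{proof}

Give every vertex weight one and take $\kappa=\kappa_0$. An edge labelled $t_l^{\pm1}$ separates the Cayley graph. If $t_l$ does not occur in $\bar p$, the segment of radius $10\sigma$ about the first such edge of $\gamma$ is therefore new, provided that it fits in $\gamma$. Hence \emph{$x$ involves at most $m_0$ generators $t_l$ absent from $\bar p$, where $m_0$ is elementary in $N$.}

\section{Decision algorithm}\label{alg}

Regard the elements of $S$ as parameters. After adding one block of quantifiers and increasing the length polynomially, we may assume that the sentence is $Q_1x_1\dots Q_nx_n\,\phi$, with $n\ge2$ and all atomic formulas of the form $xyz=1$.

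Let $N=\exp_{O(k)}(n)$, $N\geq n$, bound the certificates of all formulas obtained by removing initial quantifiers. Here $n$ is taken at least as large as the original length. From now on, \emph{elementary} means elementary in $N$.

We work in $G_m$ with $m=nm_0$. An element of $G$ that moves a long segment of $G_m$ close to another one belongs to $G_m$. Put $\tau=n\sigma$ and $\eta=1/(100\delta)$. Let $R$ be a sufficiently large elementary number.

\subsection{Windows}

For a geodesic $\gamma$, put
\[P_R(\gamma)=\{a^{-1}b:\ a,b\text{ vertices of }\gamma,\ d(a,b)\le R\}.\]
For a family of geodesics take the union. Then $|P_{jR}|\le|P_R|^j$.

Let $\cF$ be an invariant family of oriented geodesics, $h$ a vertex, and $R'\ge R$. Consider the members of $\cF$ that pass within $\tau$ of $h$ and have both ends outside the ball $B(h,R')$. Call two of them \emph{adjacent} if their first vertices in this ball are within $\tau$ of each other, and so are their last vertices. Let $\sim_h$ be the equivalence relation generated by adjacency.

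\begin{lemma}\label{chain}
If $|P_{2R'}(\cF)|\le2^{2\eta R'}$, then $\sim_h$-equivalent geodesics run within $O(\delta)$ of each other inside $B(h,2R'/3)$.
\end{lemma}
\begin{proof}
There are at most $M=|B(1,\tau)|2^{2\eta R'}$ possible first vertices. Erase repetitions from a chain of them and apply (H1). The first vertices $a,a'$ of equivalent geodesics satisfy
\[(a|a')_h\ge R'-\tau-\delta\lceil\log_2M\rceil\ge3R'/4.\]
The same holds for their last vertices.
\end{proof}

\begin{lemma}\label{windows}
There is an elementary $C_1$, independent of $R$, with the following property. Let $\gamma$ be a geodesic for a shortest solution $x\in G_m$ over $\bar p$. Let $P_R(\bar p)$ refer to the chosen geodesics $[1,p_i]$ in $G_m$. If $|P_R(\bar p)|\le2^{\eta R/2}$, then
\[|P_R(\gamma)|\le C_1\big(|P_R(\bar p)|+R^2\big).\]
\end{lemma}
\begin{proof}
We prove the inequality for $R'=2^jR$ by descending induction on $j$. It is trivial for $R'\ge|x|$. Since $R$ is large, the inequality at $2R'$ lets us apply Lemma \ref{chain} to the translates of $\gamma$.

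Give weight one to every $R'$-th vertex of $\gamma$ and weight zero to the others. This is a $\kappa_0$-weight. Call a vertex \emph{exceptional} if the segment of radius $2R'$ about it is new or does not fit in $\gamma$. By Proposition \ref{new}, there are at most $C_2R'$ exceptional vertices, where $C_2$ is elementary and independent of $R$.

Let $a,b\in\gamma$ with $d(a,b)\le R'$, and let $h$ be a vertex midway between them. We construct translates $\gamma_0=\gamma,\gamma_1,\dots$ passing within $O(\delta)$ of $h$. Stop if the vertex of $\gamma_l$ nearest to $h$ is exceptional. Otherwise the segment of radius $2R'$ about that vertex is old. Stop also if it runs along a translate of some $[1,p_i]$.

In the remaining case it runs along another translate $\gamma_{l+1}$, adjacent to $\gamma_l$ at $h$. On $\gamma_{l+1}$, the point nearest to $h$ is strictly closer to the beginning. So the process stops.

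By Lemma \ref{chain}, $a$ and $b$ lie within $O(\delta)$ of the last translate. So, up to factors of length $O(\delta)$ on both sides, $a^{-1}b$ lies in $P_{R'}(\bar p)$ or in a fixed set of $O(C_2R'^2)$ elements.
\end{proof}

\subsection{Traces}\label{traces}

Let $P^1\subseteq\dots\subseteq P^n$ be symmetric subsets of $B(1,R)$, each with at most $2^{\eta R/2}$ elements. Let $\cF_i$ consist of the oriented geodesics with $P_R(\gamma)\subseteq P^i$, and let $\cF_0=\emptyset$. For $\cF_i$ we use the relations $\sim_h$ with radius $R_i=5^iR$. Lemma \ref{chain} applies to them.

For $\gamma\in\cF_i$, define the \emph{cylinder} $C_i(\gamma)$ as the set of vertices $h$ satisfying one of the following.
\begin{enumerate}
\item[(a)] $\gamma\sim_h\gamma'$ for some $\gamma'\in\cF_{i-1}$ with $h\in C_{i-1}(\gamma')$.
\item[(b)] $\gamma\sim_h\gamma'$ for some $\gamma'$ through $h$, and for some $h'\in B(h,\tau/2)$ the $\sim_{h'}$-class of $\gamma$ is defined and misses $\cF_{i-1}$.
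\end{enumerate}
This depends only on $P^1,\dots,P^i$, and not on the orientation of $\gamma$.

\begin{lemma}\label{cyl}
\textup{(1)} $C_i(\gamma)$ lies within $O(i\delta)$ of $\gamma$.

\textup{(2)} Let $\gamma\in\cF_i$ and $\gamma'\in\cF_j$, $j\le i$. Suppose they run within $\tau$ of each other in $B(h,2R_i)$ and have no end there. Then $h\in C_i(\gamma)$ if and only if $h\in C_j(\gamma')$.

\textup{(3)} A vertex of $\gamma$ at distance at least $2R_i$ from its ends lies within $O(i\delta)$ of $C_i(\gamma)$.
\end{lemma}
\begin{proof}
We use induction on $i$. Part (1) follows from Lemma \ref{chain}.

In (2), let first $j=i$. If $h$ is in either cylinder, then the suitably oriented geodesics are adjacent at every $h'\in B(h,\tau/2)$. So (a) and (b) mean the same for both. It remains to compare $C_i(\gamma)$ with $C_{i-1}(\gamma)$ for $\gamma\in\cF_{i-1}$. Here (b) fails. By Lemma \ref{chain} and induction, (a) is equivalent to $h\in C_{i-1}(\gamma)$.

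For (3), suppose that (b) fails at the vertex $h$ of $\gamma$. Then for each $h'\in B(h,\tau/2)$ there is $\gamma_{h'}\in\cF_{i-1}$ with $\gamma\sim_{h'}\gamma_{h'}$. By induction, choose $h'\in C_{i-1}(\gamma_h)$ within $O(i\delta)$ of $h$. By Lemma \ref{chain} and (2), $h'\in C_{i-1}(\gamma_{h'})$. So (a) holds at $h'$.
\end{proof}

For points of a cylinder, write $u\prec v$ if $d(u,v)>\tau$ and $u$ precedes $v$ along $\gamma$. The \emph{height} of $v$ is
\[\#\{u:u\prec v\}-\#\{u:v\prec u\}.\]
A point more than $10\tau$ after another has greater height. The difference of heights of nearby points depends only on the nearby part of the cylinder. The non-empty level sets of the height are called \emph{slices}.

Fix a length-lexicographic ordering of the finite subsets of $G_m$. In each slice $V$, select the point $v$ for which $v^{-1}V$ comes first. It is unique because $G_m$ is torsion-free.

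The \emph{trace} of $\gamma$ is the path that starts at the beginning of $\gamma$, visits the selected points in order of height, and finishes at the end of $\gamma$. Its label is a reduced word over the alphabet $B(1,5R_n)\setminus\{1\}$, which we also call the trace. The trace of a trivial geodesic is empty, and reversing $\gamma$ inverts the trace. Lemma \ref{cyl} gives two properties.

\begin{enumerate}
\item[(T1)] If geodesics in $\cF_i$ and $\cF_j$ have subsegments with ends within $\tau$ of each other, then their traces coincide along these subsegments outside the $3R_n$-neighbourhoods of the ends.
\item[(T2)] The traces of members of $\cF_i$ form a regular language. An automaton for it can be built from $P^1,\dots,P^i$ in elementary time.
\end{enumerate}

For (T2), recall that geodesic words form a regular language \cite{Can}. Membership in $\cF_i$ and the trace are computed by a sliding window of elementary length. The relations $\sim_h$ are computed by listing the geodesic words of elementary length.

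By (T1) and thinness of triangles, there is an elementary $c_1$ with the following property. Three traces $u_1,u_2,u_3$ have product $1$ in $G$ if and only if they can be written without cancellation as
\begin{equation}\label{triangle}
u_j=\alpha_jv_j\xi_jv_{j+1}^{-1}\beta_j\qquad(j\bmod3),
\end{equation}
where $|\alpha_j|,|\beta_j|,|\xi_j|\le c_1$, and $\beta_j\alpha_{j+1}=\xi_1\xi_2\xi_3=1$ in $G$.

\subsection{Codes}\label{codes}

We compress a tuple of reduced words by alternating two kinds of stages.

In a \emph{power stage}, each maximal power $a^l$, $l\ge1$, becomes a letter $(a,l)$ with inverse $(a^{-1},l)$.

In a \emph{block stage}, we choose a linear order on the pairs $\{a,a^{-1}\}$ and a positive letter in each pair. Consider the letters that are smaller than both their neighbours. We cut after the positive ones and before the negative ones. The resulting blocks become letters.

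Both stages commute with inversion and keep words reduced. A block stage takes length $l$ to length at most $\lceil l/2\rceil$.

\begin{lemma}\label{parse}
Suppose two words have a common subword. At every stage, the letters meeting it agree in the two words, apart from at most $10$ at each end. There are no exceptions at a common end of the two words.
\end{lemma}
\begin{proof}
Suppose there are $e$ exceptions at one end. A power stage leaves at most $e+1$. A cut depends only on two letters on each side of it, and local minima are not adjacent. So a block stage leaves at most $(e+6)/2$ exceptions.
\end{proof}

A \emph{code of width $w$} records such a compression, continued until all the words have length at most one. It lists at most $w$ letters at each stage, their definitions, the orders and signs, and the final words. A block has no local minimum in its interior, so its length is at most $2w+2$. Thus only the number of stages and the exponents are unbounded.

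An \emph{extension} of a code adds words, letters and possibly stages, and retains the old data. We represent a code by a finite labelled binary tree. It has a spine with one vertex for each stage, and side branches carrying the exponents in binary.

\begin{lemma}\label{auto}
The following properties of codes of width at most $w$ are recognized by finite tree automata:

\textup{(1)} being a code, and being an extension of another code;

\textup{(2)} membership of a coded word in a given regular language;

\textup{(3)} the equalities $u=v^{-1}$ and $u=u'u''$ of coded words, letter by letter.

The automata can be built in time elementary in $w$, the size of the initial alphabet, and the size of the given automaton.
\end{lemma}
\begin{proof}
In each case we guess a bounded amount of data at every stage and check conditions between consecutive stages. These conditions involve the exponents only through linear equations, inequalities and congruences. An automaton checks these on the side branches.

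For (1), the data are the subwords of length at most four of each word, with end markers. They determine whether the powers are maximal and the cuts are correct. We also check that distinct letters have distinct definitions. Extension is checked by direct comparison.

For (2), the data are the images of the letters in the transition monoid.

For (3), inversion is checked on the final words. For concatenation, we guess at each stage words $\lambda,\mu,\xi$ of length at most $40$, asserting that
\[u'=u_0\lambda,\qquad u''=\mu u_1,\qquad u=u_0\xi u_1\]
at this stage for some $u_0,u_1$. At the last stage we check this with $u_0,u_1$ empty. If $\lambda',\mu',\xi'$ are the data one stage earlier, we require the expansions of $\lambda,\mu,\xi$ to be $\alpha\lambda'$, $\mu'\beta$ and $\alpha\xi'\beta$ for some $\alpha,\beta$. For the uncompressed words we require $\xi=\lambda\mu$.

These conditions imply $u=u'u''$. Conversely, if $u=u'u''$, let $\lambda$ be the last $10$ letters of $u'$ and $\mu$ the first $10$ letters of $u''$, or the whole words if they are shorter. By Lemma \ref{parse}, the conditions can be met.
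\end{proof}

\begin{lemma}\label{extend}
There is an elementary $W$ with the following property. Let $x$ be a shortest solution over $\bar p$. Suppose that the geodesics for $\bar p$ and a geodesic $\gamma$ for $x$ belong to the families $\cF_i$. Then any code of width $w$ for the traces of $\bar p$ has an extension of width at most $w+W$ that includes the trace of $\gamma$.
\end{lemma}
\begin{proof}
Extend the orders and signs arbitrarily, and compress the new trace. Fix a stage. For every point of the trace that separates two letters of this stage, add one to the weight of a nearest vertex of $\gamma$. By (T1) and Lemma \ref{parse}, this is a $\kappa$-weight for an elementary $\kappa\ge100R_n|B(1,\tau)|$, independent of the stage and of $w$.

Take a letter that does not occur at this stage in the words for $\bar p$ or their inverses. Extend the part of $\gamma$ under its first occurrence by weight about $10\kappa$ on both sides. This is possible for all but $O(\kappa)$ letters.

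The resulting segment is new. Otherwise (T1) and Lemma \ref{parse} would give an earlier occurrence of the letter, or an occurrence of it or its inverse in a word for $\bar p$. By Proposition \ref{new}, the number of such letters is elementary.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Put $P^0=S^{\pm1}\cup\{1\}$, $q_0=|P^0|$ and $q_i=q_{i-1}+C_1(q_{i-1}+R^2)$. Since $C_1$ does not depend on $R$, we can choose an elementary $R$ with $q_n\le2^{\eta R/2}$.

Start with a code, of some width $w_0$, for the traces of the elements of $S$. Restrict the quantifier $Q_ix_i$ to the following choices:
\begin{itemize}
\item a symmetric set $P^i\supseteq P^{i-1}$ in $B(1,R)\cap G_{im_0}$, with $|P^i|\le q_i$;
\item an extension of the current code, of width at most $w_0+iW$, by the trace of a member of $\cF_i$.
\end{itemize}
The variable $x_i$ takes the value of this trace.

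We claim that after any permitted choices for $x_1,\dots,x_{i-1}$, the rest of the formula has the same truth value with restricted quantifiers as in $G$. We use descending induction on $i$.

If the quantifier $Q_i$ has a witness or a counterexample in $G$, take a shortest one. After permuting the generators $t_l$ absent from the earlier values, it lies in $G_{im_0}$. Let $\gamma$ be a geodesic for it, and put $P^i=P^{i-1}\cup P_R(\gamma)$. By Lemmas \ref{windows} and \ref{extend}, it is given by a permitted choice. Conversely, every permitted choice gives an element of $G$. This proves the claim.

It remains to evaluate the restricted sentence. There are elementarily many sequences $P^1,\dots,P^n$, and elementarily many choices of the short words in (\ref{triangle}). All factors and partial products in (\ref{triangle}) are subwords of the traces or their inverses. By Lemma \ref{parse}, they can be added to a code with a bounded increase of width. So by Lemma \ref{auto}, the quantifier-free part is recognized by a tree automaton of elementary size. By (T2), so is the relation of being a permitted extension.

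Now eliminate the blocks of quantifiers, starting from the innermost. A block requires an elementary number of unions, intersections and projections, and at most two complementations \cite{TW}. This costs a bounded number of exponentials. There are at most $k+1$ blocks, and $N=\exp_{O(k)}(n)$. The total time is therefore $\exp_{O(k)}(n)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ae} and \ref{tower}]
The upper bounds follow from Theorem \ref{main}.

Let $\Gamma$ be free, with distinct basis elements $a,b$. Improving a theorem of Ivanov, Lee \cite{Lee} constructed a word $v$ in four variables with two properties. It vanishes exactly on the tuples that generate a cyclic subgroup, and two tuples on which it takes the same non-trivial value are conjugate. Since $a$ and $b$ have trivial common centralizer, $(x,y)\mapsto v(x,y,a,b)$ is injective.

By \cite[Chapter 8]{FR}, deciding the theory of any infinite set with an injective binary operation requires, infinitely often, time at least a tower of twos of height linear in the length of the input. Substituting $v$ for the operation increases lengths polynomially. This gives the lower bound.
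\end{proof}

\end{document}
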